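\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\K}{\mathrm K}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\Yp}{\mathsf Y^+}
\newcommand{\Yr}{\underline{\mathsf Y}^+}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Serre Relations, Hall Algebra and Vacuum Character\\ of the Quiver Yangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the quiver Yangian of an arbitrary consistent brane tiling, with or without compact $4$-cycles, at generic equivariant parameters. We prove that its positive half, modulo one explicit family of Serre relations for each term of the superpotential, is isomorphic to the entire localized cohomological Hall algebra. We also prove that its vacuum character equals the crystal melting partition function to all orders. The main step is a theorem on the Hall algebras of quivers with a reddening sequence, which we apply to the universal cover of the tiling. That theorem also proves a conjecture of Gaiotto, Grygoryev and Li for such quivers, when the potential is positively graded.
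\end{abstract}

\section{Introduction}

Bound states of D-branes on a toric Calabi-Yau threefold are counted by a statistical model of crystal melting \cite{MR,OY}. There are two constructions of an algebra acting on these states. The cohomological Hall algebra (CoHA) of Kontsevich and Soibelman \cite{KS} is defined geometrically, from a quiver $Q$ and a superpotential $W$. The quiver Yangian of Li and Yamazaki \cite{LY} is defined by quadratic relations, which were read off from an action on the crystals.

The quadratic relations are incomplete. Already at three atoms for $\C^3$, they leave more states than there are crystals. Three problems were therefore left open in \cite{LY}:
\begin{enumerate}
\item Find the missing Serre relations for a general toric threefold. Li and Yamazaki suggested that they come from the terms of $W$.
\item Identify the positive half of the resulting reduced algebra with the CoHA.
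\item Show that its vacuum character is the crystal partition function. The computations in \cite{LY} reach four atoms for $\C^3$ and $(\C^2/\mathbb Z_3)\times\C$.
\end{enumerate}

The closest subsequent work is that of Negu\c t \cite{N}, on the trigonometric version of the algebra \cite{GLY,NW}. For quivers satisfying a condition he calls shrubbiness, he found a complete set of Serre relations indexed by faces, and described the $K$-theoretic Hall algebra \emph{modulo torsion}. He noted that the relations have rational analogues. He left open whether these suffice, and whether every toric quiver is shrubby. For tripled quivers, the CoHA embeds in a shuffle algebra \cite{SV,Dav}, and spherical generation of the localized shuffle algebra was proved recently \cite{JN,MW}. The toric threefolds with tripled quivers are $(\C^2/\mathbb Z_n)\times\C$. Spherical subalgebras for some other geometries were studied in \cite{RSYZ}. We know of no earlier solution of the second or third problem in the presence of compact $4$-cycles.

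In this paper we solve all three problems, for every consistent tiling and generic parameters (Theorem \ref{main}). For the first we prove shrubbiness and transfer Negu\c t's theorem to the rational setting. The second and third need a different idea.

Near any point of its spectrum, each algebra looks like the corresponding algebra for the universal cover of $Q$, with no equivariant parameters. Finite pieces of the cover admit reddening sequences of mutations. We show that such a quiver has no stable representations in the attractor chamber other than the simple ones. Every other dimension vector can then be broken up by wall crossing, which gives both generation and the absence of torsion (Theorem \ref{red}). This step builds on Mou's reflection functors \cite{Mou}. Mou and Qin \cite{Mou,Qin} proved a numerical counterpart, the equality of the stability and cluster scattering diagrams.

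Section \ref{sec:review} reviews tilings and Hall algebras, and section \ref{sec:alg} states the relations and the main theorem. Section \ref{sec:serre} proves that the relations are complete. Sections \ref{sec:red} and \ref{sec:coha} identify the CoHA, and section \ref{sec:vac} treats the vacuum module. Examples are in section \ref{sec:ex}, and section \ref{sec:sum} lists what remains open.

\section{Review: Crystals and Hall Algebras}\label{sec:review}

\subsection{Periodic Quiver}

Let $Q$ be a quiver on the two-dimensional torus whose faces are discs bounded by oriented cycles. We assume that mass terms have been integrated out, so all faces have length at least three. The superpotential $W$ is the sum of the clockwise faces minus the sum of the counterclockwise ones. The vertices of $Q$ are called colors. Let $\fQ$ be the lift of $Q$ to the plane.

A zigzag path turns alternately maximally left and maximally right. We assume that $Q$ is \emph{consistent}: no zigzag path of $\fQ$ is closed or uses an arrow twice, and no two of them pass through two common arrows in the same order. Every toric diagram arises from a consistent quiver \cite{Gul,IU}.

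Removing an arrow from either of its two faces leaves a path. The F-term relation of that arrow is the move replacing one of these paths by the other. Modulo these moves, the loop $\omega$ around a face depends only on its base point and commutes with all arrows. We use two consequences of consistency; see \cite[Theorem A]{BS} and the discussion following it.
\begin{itemize}
\item[(F1)] The classes of paths between two given vertices of $\fQ$ are $\omega^np$, $n\ge0$, for one minimal path $p$, and these classes are distinct. The same holds inside any union of faces that is a closed disc, using only the moves of its interior arrows.
\item[(F2)] Every arrow of $Q$ lies in a perfect matching. Summing over matchings gives the arrows positive degrees for which all faces have the same degree.
\end{itemize}

\begin{lemma}\label{simple}
The quiver $\fQ$ has no loops, $2$-cycles or parallel arrows. Each face is bounded by a simple cycle, and every arrow joining two vertices of that cycle belongs to it.
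\end{lemma}
\begin{proof}
No move applies to a single arrow, so (F1) excludes loops and parallel arrows. A $2$-cycle is equivalent to a power of $\omega$, so some move applies to it. It is then part of a triangle whose third arrow is a loop, which is impossible.

A proper arc $q$ of a face has smaller degree than $\omega$. It is therefore minimal, and not closed. An arrow with the same endpoints is equivalent to some $\omega^nq$, and so equals $q$.
\end{proof}

We give each arrow $I$ a charge $h_I$ in a lattice $\Gamma$, with sum zero around each face. The charges are \emph{generic} if every non-contractible closed walk has non-zero total charge, where an arrow traversed backwards counts as $-h_I$. This holds for the $|Q_0|+1$ free parameters of \cite{LY}, and for the two that remain after its vertex constraints. We assume it throughout, and work over
\[
\F=\operatorname{Frac}\Sym(\Gamma\otimes\C).
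\]

\subsection{Molten Crystals}

Fix a vertex $\mathfrak o$ of $\fQ$ of color $1$. Let $p_v$ be the minimal path from $\mathfrak o$ to $v$, and $h(v)$ its charge. By genericity, $v$ is determined by its color and $h(v)$.

The paths from $\mathfrak o$ span a module $\sP=\bigoplus_v\C[\omega]p_v$ over the Jacobian algebra of $\fQ$. Its basis elements $\omega^np_v$ are the atoms above $v$. A \emph{molten crystal} $\K$ is a finite set of atoms whose complement spans a submodule. If $\K$ has $n_v$ atoms above $v$, this submodule is $\bigoplus_v\C[\omega]g_v$ with $g_v=\omega^{n_v}p_v$. For arrows $I:v\to u$ we have
\begin{equation}\label{matching}
I\cdot g_v=\omega^{m_I(\K)}g_u,\qquad m_I(\K)\ge0,\qquad \sum_{I\in F}m_I(\K)=1\quad\text{for every face }F.
\end{equation}

\subsection{Shuffle Algebra and CoHA}\label{sec:def}

The following definitions are from \cite{KS}. They apply to any quiver with a potential that is homogeneous for some positive degrees of the arrows. We call such a potential \emph{positively graded}. Zero charges, with $\F=\C$, are allowed here.

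For a dimension vector $d$, take a set $B$ of labels $\alpha$ with colors $a_\alpha$, containing $d_a$ labels of color $a$. Let $\fS_d$ be its group of color-preserving permutations. Put $P_d=\F[x_\alpha:\alpha\in B]$, $\Lambda_d=P_d^{\fS_d}$, and
\begin{equation}
Z_{\alpha\beta}=\prod_{I:a_\alpha\to a_\beta}(x_\beta-x_\alpha-h_I),\qquad
\zeta_{\alpha\beta}=\frac{Z_{\alpha\beta}}{(x_\beta-x_\alpha)^{\delta_{a_\alpha a_\beta}}}.
\end{equation}
The shuffle product on $\Lambda=\bigoplus_d\Lambda_d$ is
\[
g'*g''=\sum_{B=B'\sqcup B''}g'(x_{B'})\,g''(x_{B''})\prod_{\alpha\in B',\,\beta\in B''}\zeta_{\alpha\beta}.
\]
The \emph{spherical subalgebra} $\sS\subset\Lambda$ is generated by the polynomials in one variable. Each $\sS_d$ is an ideal of $\Lambda_d$.

For an invariant function $f$ on a smooth $G$-variety $X$, write
\[
H_G(X,f)=H^*_G\bigl(X,\{\operatorname{Re}f>0\};\C\bigr).
\]
Let $R_d$ be the vector space of representations, $G_d=\prod_aGL_{d_a}$, and $f=\Tr W$. The torus $T=\Hom(\Gamma,\C^*)$ rescales the arrows, so that the matrix entry of $I$ from $\alpha$ to $\beta$ has weight $x_\beta-x_\alpha-h_I$. The localized CoHA is
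\begin{equation}
\sH=\bigoplus_d\sH_d,\qquad \sH_d=H_{T\times G_d}(R_d,f)\otimes_{H_T^*(\mathrm{pt})}\F.
\end{equation}
Since $W$ is positively graded, this is the usual cohomology of vanishing cycles. From now on all $T$-equivariant cohomology is tensored with $\F$.

For a decomposition $\tau=(d^1,\dots,d^r)$ of $d$, let $R_\tau\subset R_\tau^+\subset R_d$ be the block diagonal and block triangular representations, with $d^1$ the subrepresentation. Define $G_\tau\subset G_\tau^+\subset G_d$ likewise. The Thom--Sebastiani isomorphism identifies $\bigotimes_i\sH_{d^i}$ with $H_{T\times G_\tau}(R_\tau,f)$. The product pulls such a class back to $R_\tau^+$ and pushes it forward along the proper map
\begin{equation}\label{mult}
m_\tau:G_d\times_{G_\tau^+}R_\tau^+\to R_d.
\end{equation}
The map from relative to absolute cohomology is an algebra homomorphism $\iota:\sH\to\Lambda$, and it is $\Lambda_d$-linear in degree $d$.

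\section{The Reduced Quiver Yangian}\label{sec:alg}

\subsection{Generators and Quadratic Relations}

The positive half $\Yp$ of the quiver Yangian is the algebra generated by the modes of the fields $e^{(a)}(z)=\sum_{n\ge0}e^{(a)}_nz^{-n-1}$, subject to
\begin{equation}\label{ee}
e^{(a)}(z)\,e^{(b)}(w)\sim(-1)^{\delta_{ab}+|a\to b|}\,
\frac{\prod_{I:a\to b}(z-w+h_I)}{\prod_{I:b\to a}(z-w-h_I)}\;e^{(b)}(w)\,e^{(a)}(z).
\end{equation}
Here $|a\to b|$ is the number of arrows from $a$ to $b$. The symbol $\sim$ means that one clears the denominator and compares the terms of negative degree in every variable.

For $a=b$ the sign is that of \cite{LY}. For $a\ne b$ we have fixed the sign ambiguity mentioned there. Any other consistent choice multiplies the relations for $(a,b)$ and $(b,a)$ by a common sign. This only twists the product by a bicharacter of the dimension vectors.

We rewrite \eqref{ee} as follows. Let $\mathcal F_d$ be the free $P_d$-module on the linear orders $\sigma=(\alpha_1,\dots,\alpha_n)$ of $B$. The rule
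\[
x_{\alpha_1}^{k_1}\cdots x_{\alpha_n}^{k_n}\,\sigma\longmapsto e^{(a_{\alpha_1})}_{k_1}\cdots e^{(a_{\alpha_n})}_{k_n}
\]
identifies the $\fS_d$-coinvariants of $\mathcal F_d$ with the degree $d$ part of the free algebra. Put
\[
\zeta_\sigma=\prod_{\alpha\text{ before }\beta}\zeta_{\alpha\beta},\qquad [\sigma]=\sigma/\zeta_\sigma .
\]
Suppose that $\sigma=(\dots\alpha,\beta\dots)$ and $\sigma'=(\dots\beta,\alpha\dots)$ differ by one adjacent exchange. The relations \eqref{ee} correspond to the $P_d$-span of the elements
\begin{equation}\label{quad}
\zeta_\sigma Z_{\beta\alpha}\bigl([\sigma]-[\sigma']\bigr)
=Z_{\beta\alpha}\,\sigma-(-1)^{\delta_{a_\alpha a_\beta}}Z_{\alpha\beta}\,\sigma'.
\end{equation}
The map $\Pi(p\,\sigma)=\sum_{w\in\fS_d}w(p\,\zeta_\sigma)$ kills these elements. It defines a surjective homomorphism $\Pi:\Yp\to\sS$.

\subsection{Serre Relations}

Let $F$ be a face with arrows $I_c:a_c\to a_{c+1}$, where $c\in\mathbb Z/k$ is represented by $1,\dots,k$. Colors may repeat. Take labels $1,\dots,k$ of these colors, and put
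\[
\ell_c=x_{c+1}-x_c-h_{I_c},\qquad \sigma_c=(c,c-1,\dots,1,k,\dots,c+1).
\]
Then $\sum_c\ell_c=0$. The locus $\ell_1=\dots=\ell_k=0$ is called a \emph{wheel}. Define
\begin{equation}\label{rF}
r_F=D\sum_{c=1}^k\ell_c\,[\sigma_c],\qquad
D=\frac{\prod_{\alpha\ne\beta}Z_{\alpha\beta}}{\prod_c\ell_c\ \prod_{\alpha<\beta,\ a_\alpha=a_\beta}(x_\beta-x_\alpha)}.
\end{equation}
We impose $p\,r_F=0$ for all polynomials $p$. In terms of fields this is the \textbf{face relation}
\begin{equation}\label{serre}
\boxed{\ \sum_{c=1}^k\epsilon_c\,
\frac{\prod_{\alpha\text{ before }\beta\text{ in }\sigma_c}Z_{\beta\alpha}}{\prod_{b\ne c}\ell_b}\;
e^{(a_c)}(x_c)\,e^{(a_{c-1})}(x_{c-1})\cdots e^{(a_{c+1})}(x_{c+1})\sim0\ }
\end{equation}
where $\epsilon_c$ has a factor $-1$ for each pair of labels of equal color that appears in $\sigma_c$ in decreasing order. This is the rational analogue of the relation in \cite{N}. The coefficients are polynomials: for $b\neq c$, the label $b+1$ precedes $b$ in $\sigma_c$, and $\ell_b$ divides $Z_{b,b+1}$.

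The \emph{reduced} algebra $\Yr$ is the quotient of $\Yp$ by all face relations.

\begin{lemma}\label{support}
We have $\Pi(p\,r_F)=0$. Moreover, each $\ell_c\,r_F$ is a polynomial combination of the elements \eqref{quad}.
\end{lemma}
\begin{proof}
The first claim follows from $\sum_c\ell_c=0$. For the second, cyclic symmetry reduces us to
\[
\ell_k\,r_F=\sum_{c\ne k}D\,\ell_c\ell_k\bigl([\sigma_c]-[\sigma_k]\bigr).
\]
Pass from $\sigma_c$ to $\sigma_k$ by adjacent exchanges that move the block $(k,\dots,c+1)$ through the block $(c,\dots,1)$. For $b\ne c,k$, the label $b+1$ precedes $b$ throughout, and this pair is never exchanged. At the step $\sigma\to\sigma'$ exchanging $\alpha$ and $\beta$, it follows that
\[
\frac{D\,\ell_c\ell_k}{\zeta_\sigma Z_{\beta\alpha}}
=\pm\frac{\prod_{\gamma\text{ before }\gamma',\ (\gamma,\gamma')\ne(\alpha,\beta)}Z_{\gamma'\gamma}}{\prod_{b\ne c,k}\ell_b}
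\]
is a polynomial. Summing over the steps proves the claim.
\end{proof}

In particular it is enough to impose $x_1^n\,r_F=0$, which is one relation for each face and each $n\ge0$.

\subsection{Main Result}

Following the state counting of \cite{LY}, we define the \emph{vacuum module} $\sV$ as the left $\Yr$-module generated by a vector $|\emptyset\rangle$, subject only to
\begin{equation}\label{vac}
e^{(a)}_n|\emptyset\rangle=0\qquad\text{for }(a,n)\ne(1,0).
\end{equation}

\begin{theorem}\label{main}
Let $Q$ be a consistent periodic quiver with generic charges.
\begin{enumerate}
\item The map $\Pi:\Yr\to\sS$ is an isomorphism. Moreover, $\sS_d$ consists of the symmetric polynomials that vanish whenever some of their variables lie on a wheel.
\item The map $\iota$ is an isomorphism from $\sH$ onto $\sS$. Hence $\sH\cong\Yr$.
\item If $|\K(a)|$ denotes the number of atoms of color $a$ in a molten crystal $\K$, then
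\[
\sum_d\dim_\F\sV_d\ \prod_aq_a^{d_a}=\sum_{\K}\prod_aq_a^{|\K(a)|}.
\]
\end{enumerate}
\end{theorem}

Proposition \ref{rep} will also identify $\sV$ with the crystal representation of \cite{LY}.

\section{Completeness of the Serre Relations}\label{sec:serre}

We show that the rational and trigonometric problems have the same local form. Comparisons of this kind through completions are familiar from \cite{GTL}; see \cite{KuS} for Hall algebras.

\subsection{The Trigonometric Algebra}

Choose an injective homomorphism $\Gamma\to\mathbb R_{>0}$, and let $t_I$ be the image of $h_I$. Work over $\C$ with Laurent polynomials in variables $z_\alpha$. Replace $x_\beta-x_\alpha-h_I$ by $1-t_Iz_\alpha/z_\beta$, and $x_\beta-x_\alpha$ by $1-z_\alpha/z_\beta$. For a face put
\[
w_c=z_1t_{I_1}\cdots t_{I_{c-1}}/z_c,\qquad
\ell_c=w_c-w_{c+1}=w_c\,(1-t_{I_c}z_c/z_{c+1}).
\]
Define the relations by the left side of \eqref{quad} and by \eqref{rF}. Lemma \ref{support} holds with the same proof, with monomials in place of signs. Multiplying the $c$-th coefficient of the series $e_F$ of \cite{N} by $\zeta_{\sigma_c}$ gives $D\ell_c$, up to a monomial independent of $c$. These are therefore the relations of \cite{N}.

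The quiver is \emph{shrubby} if the following holds for any two distinct paths of $\fQ$ with the same endpoints: one of them contains a face boundary with one arrow removed, and that arrow lies in the closed region between the paths. Negu\c t's result is the following.

\begin{quote}
\textbf{Theorem} \cite{N}. If $Q$ is shrubby, the trigonometric map $\Pi$ is injective modulo the quadratic and face relations. Its image consists of the symmetric Laurent polynomials that vanish on all wheels.
\end{quote}

His assumption on the parameters is that paths from one vertex to two different lifts of a color have different values of $\prod|t_I|$. Our $t_I$ satisfy it.

\begin{lemma}
Every consistent quiver is shrubby.
\end{lemma}
\begin{proof}
We first find subpaths $q,q'$ with common endpoints that bound a disc. If one of the given paths repeats a vertex, take $q$ to be a simple cycle in it and $q'$ trivial. Otherwise, start where the paths first diverge, and follow one of them until it meets the other again.

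Apply (F1) to this disc. After possibly exchanging $q$ and $q'$, moves inside the disc turn $q$ into $q'$ followed by $n\ge0$ turns around a face. If a move is needed, the first one exhibits the required subpath of $q$. If none is needed, then $n\ge1$ and $q$ contains a whole face boundary.
\end{proof}

\subsection{Local Form of the Algebra}

Let $\widehat Q$ be the quiver with vertices $(a,u)\in Q_0\times\overline\F$ and arrows $(a,u)\to(b,u+h_I)$ for $I:a\to b$. In the trigonometric case use $Q_0\times\C^*$ and $(a,u)\to(b,t_Iu)$. By genericity, in both cases $\widehat Q$ is a disjoint union of infinitely many copies of $\fQ$.

A point $\xi=(\xi_\alpha)$ places the label $\alpha$ at the vertex $v_\alpha=(a_\alpha,\xi_\alpha)$. This defines a dimension vector $\delta$ of $\widehat Q$, and the stabilizer of $\xi$ in $\fS_d$ is $\fS_\delta$. The \emph{local model} is the rational construction of section \ref{sec:alg} for $\widehat Q$, in degree $\delta$, with zero charges and variables $y_\alpha$.

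\begin{lemma}\label{local}
In either case, complete the map $\Pi:\Yr_d\to\Lambda_d$ at the orbit of $\xi$. The result is isomorphic to the map $\Pi$ of the local model, completed at $y=0$. The isomorphism matches the ideals of symmetric functions that vanish on wheels.
\end{lemma}
\begin{proof}
Let $\widehat P$ be the completion of $P_d$ at $\xi$. The completion of a finite $P_d$-module along the orbit is a direct sum over its points, which $\fS_d$ permutes transitively. We may thus keep the summand at $\xi$ and replace $\fS_d$ by $\fS_\delta$, both in the coinvariants and in the sum defining $\Pi$.

Put $x_\alpha=\xi_\alpha+y_\alpha$, or $z_\alpha=\xi_\alpha/(1+y_\alpha)$. A factor of $Z_{\alpha\beta}$ vanishes at $\xi$ exactly when it lifts to an arrow $v_\alpha\to v_\beta$. The denominator of $\zeta_{\alpha\beta}$ vanishes exactly when $v_\alpha=v_\beta$. Each vanishing factor is a unit times $y_\beta-y_\alpha$.

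Hence $\zeta_\sigma=u_\sigma\zeta_\sigma^{\rm loc}$, with units $u_\sigma$ that are permuted by $\fS_\delta$. The equivariant isomorphism $\sigma\mapsto u_\sigma\sigma$ sends $[\sigma]$ to $[\sigma]^{\rm loc}$. It therefore intertwines the two maps $\Pi$, and matches the elements \eqref{quad} up to units.

Now consider $r_F$ inserted into a longer word. In the basis $[\sigma]$, the other labels multiply \eqref{rF} by a product of $\zeta$'s that is independent of $c$. If some $\ell_c(\xi)\ne0$, then $\ell_c$ is a unit, and the relation is redundant by Lemma \ref{support}. Otherwise the labels go around a face of $\widehat Q$, and
\[
\ell_c=y_{c+1}-y_c\qquad\text{or}\qquad \ell_c=-\frac{y_{c+1}-y_c}{1+y_1}
\]
in the two cases. The unit is independent of $c$. So the relation becomes a unit multiple of a local face relation, and every local face relation arises in this way.

The same formulas match the wheels through $\xi$. The ideal they define is the kernel of $\Lambda_d\to\bigoplus_{\rm wheels}P_d/(\ell_1,\dots,\ell_k)$, so it is compatible with completion.
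\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The statement concerns finite $\Lambda_d$-modules. It can be checked after extending scalars to $\overline\F$ and completing at each point $\xi$. By Lemma \ref{local} it becomes a statement about the local model at $y=0$. This model is defined over $\mathbb Q$, so by faithful flatness the statement does not depend on the ground field.

The same $\delta$ arises from a point of the trigonometric problem over $\C$. There the statement holds, by Negu\c t's theorem and Lemma \ref{local}.
\end{proof}

\section{Hall Algebras of Quivers with a Reddening Sequence}\label{sec:red}

In this section $Q$ is a finite quiver, not necessarily toric. A potential is \emph{non-degenerate} if no sequence of mutations, in the sense of \cite{DWZ1}, creates a $2$-cycle. A \emph{reddening} (or green-to-red) sequence is a sequence of mutations after which all $c$-vectors are non-positive.

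\begin{theorem}\label{red}
Let $Q$ have no loops or $2$-cycles and admit a reddening sequence. Let $W$ be non-degenerate and positively graded. Then, with zero charges, $\iota$ is an isomorphism from $\sH$ onto $\sS$.
\end{theorem}

Gaiotto, Grygoryev and Li conjectured $\sH\cong\sS$ for all non-degenerate potentials \cite{GGL}. Davison disproved this for the Markov quiver with a cubic potential \cite{Markov}. The reddening hypothesis therefore cannot simply be dropped.

\subsection{Absence of Attractor Modules}

A module will mean a finite-dimensional nilpotent representation satisfying the F-term relations. Let $S_k$ be the simple module at the vertex $k$, and $\mathbf e_k$ its dimension vector. Define
\[
\mathrm{in}_k(d)=\sum_{i\to k}d_i,\qquad \mathrm{out}_k(d)=\sum_{k\to j}d_j,\qquad
\langle d,n\rangle=\sum_kn_k\bigl(\mathrm{in}_k(d)-\mathrm{out}_k(d)\bigr).
\]
The form $\langle\,,\rangle$ is antisymmetric.

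We call a module $M$ of dimension $d\neq0$ an \emph{attractor module} if there is a rational linear form $\eta$ with $\eta(d)=0$ such that
\[
\Theta(n):=\bigl(\langle d,n\rangle,\ \eta(n)\bigr)
\]
is lexicographically negative on every non-zero proper submodule. Thus $M$ is stable for a small perturbation of $\langle d,\cdot\rangle$.

We use the reflection functors of \cite[Theorem 4.9]{Mou}. Let $(Q',W')$ be the mutation of $(Q,W)$ at $k$. There is an equivalence $\Phi$ from the modules with $\Hom(S_k,M)=0$ to the $(Q',W')$-modules with $\Hom(M',S'_k)=0$. Both $\Phi$ and its inverse preserve short exact sequences. On dimension vectors $\Phi$ acts by the involution $s$ that replaces $n_k$ by $\mathrm{out}_k(n)-n_k$. The mutation rule for arrows is the identity $\langle sd,sn\rangle_{Q'}=\langle d,n\rangle_Q$.

\begin{lemma}\label{mutate}
Let $M$ be a non-simple attractor module of dimension $d$. Then $(Q',W')$ has a non-simple attractor module of dimension $d'$, where
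\begin{equation}\label{trop}
d'_k=\min\bigl(\mathrm{in}_k(d),\mathrm{out}_k(d)\bigr)-d_k,\qquad d'_i=d_i\quad(i\ne k).
\end{equation}
\end{lemma}
\begin{proof}
An attractor module supported at one vertex is simple, so $d$ is not proportional to $\mathbf e_k$. The conditions on $\eta$ are open, so we may assume $\eta(\mathbf e_k)\ne0$.

Suppose first that $\Theta(\mathbf e_k)>0$. Then $\mathrm{in}_k(d)\ge\mathrm{out}_k(d)$, and $S_k$ is not a submodule of $M$. Thus $M'=\Phi(M)$ is defined and has dimension $d'=sd$. Put $\Theta'=\Theta\circ s$. Its first component is $\langle d',\cdot\rangle$, it vanishes on $d'$, and $\Theta'(\mathbf e_k)=-\Theta(\mathbf e_k)$.

Let $N'\subset M'$ be a non-zero proper submodule. Let $N\subset N'$ be generated by the components of $N'$ at the vertices other than $k$. Then $\dim N'=\dim N+r\mathbf e_k$ with $r\ge0$. None of $N$, $M'$ and $M'/N$ has a non-zero map to $S'_k$. Hence $\Phi^{-1}N$ is a proper submodule of $M$, and
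\[
\Theta'(\dim N')=\Theta(\dim\Phi^{-1}N)-r\,\Theta(\mathbf e_k)<0.
\]
The inequality is strict because $N\ne0$ or $r>0$. So $M'$ is an attractor module.

If $\Theta(\mathbf e_k)<0$, apply this argument to the dual module over the opposite quiver, with $-\Theta$, and dualize again. This exchanges $\mathrm{in}_k$ and $\mathrm{out}_k$, and again gives \eqref{trop}.

Finally, suppose that $d'=\mathbf e_j$. If $j=k$, then $d$ is supported at $k$. If $j\ne k$, the minimum in \eqref{trop} is zero because there are no $2$-cycles, so $d=\mathbf e_j$. Both cases are excluded.
\end{proof}

\begin{proposition}\label{empty}
Under the hypotheses of Theorem \ref{red}, every attractor module is simple. Consequently, if $d$ is supported on at least two vertices, there is a rational linear form $\theta$ with $\theta(d)=0$ for which no module of dimension $d$ is semistable.
\end{proposition}
\begin{proof}
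Consider the coefficient-free cluster algebra of $Q$, with initial variables $X_i$. Its cluster variables are Laurent polynomials with non-negative coefficients \cite{LS}. A variable with $g$-vector $g$ contains the monomial $X^g$, because its $F$-polynomial has constant term $1$ \cite{FZ,DWZ2}. After a reddening sequence the $c$-vectors are the $-\mathbf e_i$ in some order \cite[Proposition 2.10]{BDP}, and hence so are the $g$-vectors \cite{NZ}. So for each $i$, some cluster variable contains the monomial $X_i^{-1}$.

Suppose that a non-simple attractor module has dimension $d$. Substitute $X_i=t^{d_i}$. In the exchange relation
\[
X_kX_k'=\prod_{i\to k}X_i+\prod_{k\to j}X_j
\]
nothing cancels, so the lowest exponents of $t$ transform by \eqref{trop}. By Lemma \ref{mutate}, the lowest exponents in every cluster form the dimension vector of a module. They are therefore non-negative. But the variable containing $X_i^{-1}$ has lowest exponent at most $-d_i$. Hence $d=0$, a contradiction.

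For the second claim, choose $\eta$ with $\eta(d)=0$, and with $\eta(n)\ne0$ for all $0\le n\le d$ not proportional to $d$. Put $\theta=\langle d,\cdot\rangle+\varepsilon\eta$, with $\varepsilon>0$ so small that $\theta(n)$ has the sign of $\Theta(n)$ for all $0\le n\le d$. A semistable module of dimension $d$ has a stable Jordan--H\"older factor. The dimension of this factor is proportional to $d$, so it is a non-simple attractor module. This is impossible.
\end{proof}

\subsection{Wall Crossing}

The next two lemmas hold for any quiver with a positively graded potential. They are versions of standard arguments \cite{AB,FR,DM}. We include proofs because we need both generation and injectivity.

Fix a rational linear form $\theta$, with slope function $\theta(n)/\sum_an_a$. Let $R_d^{ss}\subset R_d$ be the semistable locus.

\begin{lemma}\label{HN}
For arbitrary charges, the restriction $\sH_d\to H_{T\times G_d}(R_d^{ss},f)$ has the following properties.
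\begin{enumerate}
\item[(a)] It is surjective.
\item[(b)] Its kernel is the sum of the products $\sH_{d^1}*\dots*\sH_{d^r}$, over the Harder--Narasimhan types $\tau=(d^1,\dots,d^r)$ with $r\ge2$.
\item[(c)] A class in the kernel is zero if it restricts to zero on $R_\tau$ for all these $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the Harder--Narasimhan strata $\Sigma_0=R_d^{ss},\Sigma_1,\dots$ compatibly with their polygons. Then $U_j=\Sigma_0\cup\dots\cup\Sigma_j$ is open, and $\Sigma_j$ is a closed submanifold of it. If $\Sigma_j$ has type $\tau$, then over $U_j$ the map \eqref{mult} is the embedding $i:\Sigma_j\to U_j$. Its source is induced from the preimage of $R_\tau^{ss}=\prod R_{d^i}^{ss}$ under $R_\tau^+\to R_\tau$. The function $f$ is constant on the fibres of this linear projection, so
\[
H_{T\times G_d}(\Sigma_j,f)=H_{T\times G_\tau}(R_\tau^{ss},f).
\]

The composition $i^*i_*$ is multiplication by the Euler class of the normal bundle. Choose a central $\C^*\subset G_\tau$ with distinct weights on the blocks. It acts trivially on $R_\tau$ and with non-zero weights on the normal bundle. The cohomology is a polynomial module in the corresponding variable, and the Euler class has a non-zero scalar as its leading coefficient. Hence $i^*i_*$ is injective, and the Gysin sequences are short exact:
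\[
0\to H(\Sigma_j,f)\xrightarrow{\,i_*\,}H(U_j,f)\to H(U_{j-1},f)\to0.
\]
This proves (a).

Let $\gamma\ne0$ lie in the kernel, and take the least $j\ge1$ with $\gamma|_{U_j}\ne0$. Then $\gamma|_{U_j}=i_*\gamma'$ with $\gamma'\neq0$, so $\gamma$ restricts to $i^*i_*\gamma'\ne0$ on $R_\tau^{ss}$. This proves (c).

By (a) and Thom--Sebastiani, $\gamma'$ extends to $R_\tau$. Subtracting the corresponding product from $\gamma$ gives a class that vanishes on $U_j$, and we can iterate. Conversely, these products lie in the kernel because the image of $m_\tau$ is unstable. This proves (b).
\end{proof}

We also need a comparison with vanishing cycles. Let $X$ be a smooth $\C^*$-variety, and $\pi:X\to X_0$ an equivariant projective map to an affine variety that $\C^*$ contracts to a point. Let $f$ be a function of positive weight on $X_0$. Then
\begin{equation}\label{crit}
H(X,f)=H^*(X,\varphi_f\C),\qquad\text{where}\quad \varphi_f=R\Gamma_{\operatorname{Re}f\le0}(\,\cdot\,)|_{f=0}.
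\end{equation}
Indeed, $\varphi_f$ commutes with $R\pi_*$, and the contraction identifies both sides with the stalk of $\varphi_fR\pi_*\C$ at the fixed point. So $H(X,f)$ vanishes if $f$ has no critical point on $X$. It is one-dimensional if there is a single critical point and that point is non-degenerate.

\begin{lemma}\label{vanish}
If no module of dimension $d$ is semistable, then $H_{G_d}(R_d^{ss},f)=0$.
\end{lemma}
\begin{proof}
The grading of the arrows contracts $X_0=R_d/\!/G_d$ to a point, and the semistable moduli space is projective over $X_0$. The image in $X_0$ of the semistable critical locus is therefore closed and $\C^*$-stable. If it were non-empty it would contain the fixed point, and there would be a nilpotent semistable critical point. So $f$ has no critical point on $R_d^{ss}$.

Add $N$ vectors at each vertex. Let $U$ be the open set where the representation is semistable and no proper subrepresentation of the same slope contains all the vectors. The group $G_d$ acts freely on $U$, and $U/G_d$ is smooth and projective over $X_0$ \cite{ER}. By \eqref{crit}, $H_{G_d}(U,f)=0$.

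The set $U$ contains all semistable points at which the vectors span. The codimension of its complement thus tends to infinity with $N$. In any fixed degree, $H_{G_d}(U,f)=H_{G_d}(R_d^{ss},f)$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
We use induction on $\sum_ad_a$. If $d$ is supported at one vertex, then $R_d=0$ and $\sH_d=\Lambda_d$. This equals $\sS_d$, because the shuffle products of monomials give the Schur polynomials.

Otherwise take $\theta$ from Proposition \ref{empty}. By Lemma \ref{vanish}, the kernel in Lemma \ref{HN} is all of $\sH_d$. Part (b) and the induction hypothesis give $\iota(\sH_d)\subset\sS_d$. Equality holds because the generators of $\sS$ lie in the image of $\iota$.

Suppose that $\iota(\gamma)=0$. Restriction to $R_\tau$ commutes with passing to absolute cohomology, so $\bigotimes_i\iota_{d^i}$ kills $\gamma|_{R_\tau}$. That map is injective by induction. Hence $\gamma=0$ by part (c).
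\end{proof}

\section{The CoHA of a Toric Calabi-Yau Threefold}\label{sec:coha}

We return to a consistent periodic quiver with generic charges.

\subsection{The Universal Cover}

\begin{proposition}\label{cover}
For every finitely supported dimension vector $\delta$ of $\widehat Q$, the map $\iota:\sH_\delta(\widehat Q)\to\Lambda_\delta$, with zero charges, is injective with image $\sS_\delta(\widehat Q)$.
\end{proposition}
\begin{proof}
Any finite set of vertices of $\fQ$ lies in the interior of a disc made of faces. To obtain one, take a large finite set of faces connected through edges, and fill its holes. Let $Q^\circ$ be the full subquiver on the interior vertices, with the restricted potential $W^\circ$. We check the hypotheses of Theorem \ref{red} for $(Q^\circ,W^\circ)$. They then hold for finite disjoint unions, which proves the proposition.

By Lemma \ref{simple} there are no loops or $2$-cycles. By (F2), $W^\circ$ is positively graded.

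The graph dual to the disc is a plabic graph without leaves, and its trips are segments of zigzag paths. By consistency, no trip is closed or uses an edge twice, and no two trips share two edges in the same order. The graph is therefore reduced \cite[Theorem 13.2]{Pos}. Its mutable quiver is $Q^\circ$. The quiver of a reduced plabic graph has a reddening sequence \cite[Corollary 4.2]{FS}.

For non-degeneracy it suffices to show that $W^\circ$ is rigid, meaning that every cycle vanishes modulo F-term relations and cyclic rotation \cite[Corollary 8.2]{DWZ1}. By (F1), a cycle of $\fQ$ equals some $\omega^n$ with $n\geq1$. Rotation around a face moves the base point of $\omega^n$ along any chosen arrow. We can thus move it to a vertex outside $Q^\circ$. Now set all arrows outside $Q^\circ$ to zero. This kills the cycle, and sends each F-term relation either to a relation of $W^\circ$ or to zero.
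\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\xi$, $\delta$ and $\widehat P$ be as in Lemma \ref{local}, in the rational case. By faithful flatness, it suffices to show for every $\xi$ that
\begin{equation}\label{goal}
\widehat P\otimes_{\Lambda_d}\sH_d\to\widehat P\quad\text{is injective with image }\widehat P\,\sS_d.
\end{equation}

Let $T_d\subset G_d$ be the diagonal torus, and put $A=T\times T_d$. Then $H_A(R_d,f)=P_d\otimes_{\Lambda_d}\sH_d$. The characters of $A$ that vanish at $\xi$ cut out a subtorus. Its fixed space in $R_d$ is spanned by the matrix entries with $\xi_\beta-\xi_\alpha-h_I=0$. This space is $R_\delta(\widehat Q)$, and $f$ restricts to the trace of the lifted potential.

Apply the localization theorem to both $R_d$ and $\{\operatorname{Re}f>0\}$. It shows that the restriction
\[
H_A(R_d,f)\to H_A(R_\delta(\widehat Q),f)
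\]
becomes an isomorphism over $\widehat P$. It commutes with the maps to absolute cohomology, which is $P_d$ on both sides.

Choose a base vertex in each component of $\widehat Q$. Let $h(v)\in\Gamma$ be the charge of a path from it to $v$, and put $y'_\alpha=x_\alpha-h(v_\alpha)$. The weights of $R_\delta(\widehat Q)$ are then $y'_\beta-y'_\alpha$. After this change of coordinates on $A$, the factor $T$ acts trivially. So the map in \eqref{goal} is a flat base change of the map in Proposition \ref{cover}, written in the variables $y'$. It is injective, with image $\widehat P\,\sS_\delta(\widehat Q)$.

The variables $y'$ and $y$ differ by a constant on each component of $\widehat Q$. Such shifts preserve every $\zeta^{\rm loc}_{\alpha\beta}$, and hence preserve $\sS_\delta(\widehat Q)$. By Lemma \ref{local}, the image is $\widehat P\,\sS_d$.
\end{proof}

The isomorphism $\sH\cong\sS$ does not use Negu\c t's theorem.

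\section{Vacuum Module and Crystal Melting}\label{sec:vac}

\subsection{State Counting}

Let $\Hilb_d$ be the moduli space of $d$-dimensional representations of $Q$ with a generating vector at the vertex $1$. No F-term relations are imposed. This space is smooth and projective over $R_d/\!/G_d$. For $W=0$, the description of its cohomology used below is due to Franzen \cite{Fr}.

\begin{lemma}\label{hilb}
There is an isomorphism $\sV_d\cong H_T(\Hilb_d,f)$.
\end{lemma}
\begin{proof}
Add a vertex $\infty$ of dimension one and an arrow $\infty\to1$ of charge zero. Take $\theta(n)=n_\infty$. The semistable points are those at which the framing vector generates. The other strata are indexed by decompositions $d=d'+d''$ with $d''\ne0$, where $d'$ is the dimension of the generated subrepresentation.

The proof of Lemma \ref{HN} applies with gauge group $G_d$, using the $\C^*$ that scales the $d''$ block. The framed representation space is a vector bundle over $R_d$, so its cohomology is $\sH_d$. Requiring the vector to lie in the subrepresentation contributes the Euler class $\chi=\prod x_\alpha$, taken over the labels of color $1$ in the $d''$ block. Thus
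\[
H_T(\Hilb_d,f)=\sH_d\Big/\sum_{d''\ne0}\sH_{d'}*(\chi\,\sH_{d''}).
\]

By Theorem \ref{main}(2), $\sH_{d''}=\sum_a\sH_{d''-\mathbf e_a}*\sH_{\mathbf e_a}$. Also $\chi\,(g'*g'')=(\chi g')*(\chi g'')$. The denominator is therefore $\sum_a\sH_{d-\mathbf e_a}*(\chi\,\sH_{\mathbf e_a})$. Under $\sH\cong\Yr$, this is the degree $d$ part of the left ideal in \eqref{vac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
The fixed points were analyzed by Mozgovoy and Reineke \cite{MR}. We give the argument in the form needed here.

A $T$-fixed point of $\Hilb_d$ is a $\Gamma$-graded representation generated in degree zero. By genericity, this is a representation of $\fQ$ generated at $\mathfrak o$. Localization gives
\[
H_T(\Hilb_d,f)=\bigoplus_\delta H(\Hilb_\delta(\fQ),f)\otimes\F,
\]
where $\delta$ runs over the dimension vectors of $\fQ$ that project to $d$.

The critical scheme of $f$ on $\Hilb_\delta(\fQ)$ parametrizes the quotients $\sP/N$ of dimension $\delta$. On such a quotient $\omega$ is nilpotent, because a cycle that leaves the finite support is a power of $\omega$. Hence $N=\bigoplus_v\C[\omega]g_v$ with $g_v=\omega^{\delta_v}p_v$. There is thus one critical point if $\delta$ counts the atoms of a molten crystal $\K$, and none otherwise.

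The tangent space to the critical scheme is $\Hom(N,\sP/N)$. For an element $\phi$ of it, write
\[
\phi(g_v)=\sum_{j\ge1}c_{v,j}\,\omega^{-j}g_v\quad\text{in }\sP[\omega^{-1}]/N.
\]
If $I:v\to u$ has $m_I(\K)=0$, then $g_u=I\cdot g_v$, so $c_{u,j}=c_{v,j}$. By \eqref{matching}, these arrows include all but one arrow of each face, so they connect $\fQ$. Since $c_{v,j}=0$ whenever $\delta_v=0$, we get $\phi=0$.

Each critical point is therefore non-degenerate. By \eqref{crit} and Lemma \ref{hilb}, each crystal contributes exactly one dimension to $\sV$.
\end{proof}

\subsection{Action on Crystals}

The representation constructed in \cite{LY} has the form
\begin{equation}\label{action}
e^{(a)}(z)|\K\rangle=\sum_{\square}\frac{E(\K\to\K+\square)}{z-h(\square)}\,|\K+\square\rangle,
\end{equation}
where $\square$ runs over the atoms of color $a$ that can be added. For generic parameters the coefficients $E$ are non-zero. Their values and signs play no role below.

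\begin{proposition}\label{rep}
Suppose that \eqref{action} defines a $\Yp$-module over an extension of $\F$, with all $E\ne0$. Then the face relations hold in it, and it is isomorphic to $\sV$ over that field.
\end{proposition}
\begin{proof}
The functional $p\mapsto\langle\K'|\,p\,r_F\,|\K\rangle$ is a finite combination of evaluations of $p$ at the charges of the atoms of $\K'\setminus\K$. By Lemma \ref{support} it vanishes on the ideal $(\ell_1,\dots,\ell_k)$. Evaluations at distinct points are independent, so only points on the wheel contribute. If the functional is non-zero, $\K'\setminus\K$ thus consists of one atom above each vertex of a face $F_1$ of $\fQ$.

Let $I$ be the arrow of $F_1$ with $m_I(\K)=1$, and let $F_2$ be the other face containing $I$. By Lemma \ref{simple}, $F_2$ has a vertex outside $F_1$. So it has an arrow $J\ne I$ that enters $F_1$ from outside. By \eqref{matching}, $m_J(\K)=0$. Passing to $\K'$ adds an atom above the target of $J$ and none above its source. This gives $m_J(\K')=-1$, which is impossible. Hence the face relations hold.

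The addable atoms of one color have distinct charges, so the modes of \eqref{action} separate its terms. The empty crystal therefore generates the module, and it satisfies \eqref{vac}. The resulting surjection from $\sV$ is an isomorphism by Theorem \ref{main}(3).
\end{proof}

\section{Examples}\label{sec:ex}

We write $x_{\alpha\beta}=x_\alpha-x_\beta$, and take $h_1+h_2+h_3=0$.

\subsection{Without Compact $4$-Cycles: $(\C^2/\mathbb Z_2)\times\C$}

The appendix of \cite{LY} observes that this geometry needs cubic relations, and leaves them undetermined. Each of the two vertices has a loop of charge $h_3$, and there are arrows of charges $h_1,h_2$ in both directions. Let $e,e'$ be the two fields, in either order, and put $g(u)=(u-h_1)(u-h_2)$. For $\{i,j\}=\{1,2\}$, the relation \eqref{serre} reads
\begin{align*}
&(x_{13}-h_i)(x_{12}-h_3)(x_{32}-h_j)\,e(x_1)e'(x_3)e(x_2)\\
&\qquad\sim(x_{13}-h_i)\,g(x_{23})\,e(x_2)e(x_1)e'(x_3)+(x_{32}-h_j)\,g(x_{31})\,e'(x_3)e(x_2)e(x_1).
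\end{align*}
By Theorem \ref{main}, these four relations and \eqref{ee} reproduce the counting of $2$-colored plane partitions at every level.

\subsection{With Compact $4$-Cycles: $K_{\mathbb P^2}$ and $K_{\mathbb P^1\times\mathbb P^1}$}

Take the cyclic quivers, with three vertices and triple arrows, or four vertices and double arrows. Every face visits each color once. The relation for a face becomes
\[
\sum_c\ \prod_{b\ne c}\ \prod_{\substack{I:b\to b+1\\ I\ne I_b}}(x_{b+1}-x_b-h_I)\;
e^{(c)}(x_c)\,e^{(c-1)}(x_{c-1})\cdots e^{(c+1)}(x_{c+1})\sim0.
\]
This gives six cubic families for $K_{\mathbb P^2}$ and four quartic families for $K_{\mathbb P^1\times\mathbb P^1}$.

For $K_{\mathbb P^2}$ and $d=(1,1,1)$ their effect can be seen by hand. The quadratic relations leave nine states of the form $e^{(3)}e^{(2)}e^{(1)}|\emptyset\rangle$, with poles at $(x_1,x_2,x_3)=(0,h_i,h_i+h_j)$. Each of the six faces removes one state with $i\ne j$. The three remaining states are the straight rows of three atoms, which are the molten crystals of this dimension vector.

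\section{Summary and Discussion}\label{sec:sum}

For every consistent brane tiling with generic charges, the quadratic relations and the face relations present the whole localized CoHA. The vacuum module of this algebra has one state for each molten crystal. Several questions lie beyond these results.
\begin{itemize}
\item We have treated the positive half. Reversing all words gives the same results for the negative half. We have not identified the full quiver Yangian with a Drinfeld double.
\item At non-generic charges the cover of $Q$ can be a cylinder or a torus, and Proposition \ref{cover} does not apply. Such charges, and integral forms of the CoHA, need further work.
\item We used mutations only on finite pieces of the cover. The conjecture of \cite{LY} that Seiberg dual tilings have isomorphic quiver Yangians is not addressed.
\item Proposition \ref{empty} does not apply to the periodic quiver itself. The attractor invariants of that quiver are a separate problem \cite{MP,Xing}.
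\end{itemize}

\end{document}
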